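\documentclass{amsproc}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\one{{\bf 1}}
\def\Vol{{\rm Vol}}
\def\vol{{\rm vol}}
\def\conv{{\rm conv}}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Exceptional Lattice Polytopes\\of Maximal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Treutlein proved in dimension three, and Nill and Ziegler in every dimension, that only finitely many lattice polytopes without interior lattice points fail to project onto a lower-dimensional polytope of the same kind. We show that in every dimension $d\geq4$ the unique largest exception is a simplex built from the Sylvester sequence.\\
The same proof gives the sharp volume bound, with its equality case, for lattice polytopes with $k\geq1$ interior lattice points. This proves the conjecture of Zaks, Perles and Wills for $d\geq4$. Both results extend to interior points in a sublattice $l\Z^d$.
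\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^d$ be a lattice polytope, by which we mean a $d$-dimensional polytope with vertices in $\Z^d$. We write $P^\circ$ for its interior and $\Vol(P)=d!\vol(P)$ for its normalized volume, and we use the same notation for convex bodies. A projection of $P$ is its image under a linear map that sends $\Z^d$ onto some $\Z^n$.

Fix an integer $l\geq1$ and put $k=|P^\circ\cap l\Z^d|$. The classical case is $l=1$. For $k>0$ the volume of $P$ is bounded in terms of $d$, $k$ and $l$, by the theorems of Douglas Hensley \cite{He} and of Jeffrey Lagarias and G\"unter M. Ziegler \cite{LZ}. For $k=0$ we call $P$ hollow. Then there is no such bound, because every lattice polytope with a hollow projection is hollow. We call a hollow lattice polytope exceptional if none of its $(d-1)$-dimensional projections is hollow.

\medskip

For $l=1$, Jaron Treutlein \cite{Tr} proved that there are only finitely many exceptional polytopes of dimension three, up to unimodular equivalence. He conjectured the same for every dimension, and Benjamin Nill and Ziegler \cite{NZ} confirmed this:

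\begin{theorem}[Nill, Ziegler]
For given $d$ and $l$ there are only finitely many exceptional polytopes up to equivalence. Each of them satisfies
$$\vol(P)\leq l^d\Big(8(d-1)(8l+7)^{2^{2d-1}}+1\Big)^d.$$
\end{theorem}

The largest known examples are much smaller. Define
$$t_1=l,\qquad s_i=t_i+1,\qquad t_{i+1}=t_is_i.$$
For $l=1$ the $s_i$ form the Sylvester sequence $2,3,7,43,1807,\ldots$ In general they are pairwise coprime, and
\begin{equation}\label{sylv}
s_1\cdots s_n=\frac{t_{n+1}}{l},\qquad \frac1{s_1}+\dots+\frac1{s_n}=\frac1l-\frac1{t_{n+1}}.
\end{equation}
Put $\one=(1,\ldots,1)$.

\begin{exam}\label{example}
The following simplex goes back to J. Zaks, M. A. Perles and J. M. Wills \cite{ZPW}, see also \cite{LZ,AWW}:
$$S_{d,k}:=\conv\big(0,\ s_1e_1,\ldots,s_{d-1}e_{d-1},\ (k+1)t_de_d\big).$$
By (\ref{sylv}) it has $\Vol(S_{d,k})=(k+1)t_d^2/l$, and its interior points in $l\Z^d$ are $l(1,\ldots,1,i)$ with $1\leq i\leq k$.

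The simplex $S_{d,0}$ is exceptional. Indeed, each facet has one of the points $l\one$, $l(\one-e_i)$ in its relative interior. A projection to $\R^{d-1}$ is injective on some facet, and it maps the relative interior of that facet into the interior of the image.
\end{exam}

For $l=1$, $k\geq1$ and $d\geq3$, the Zaks--Perles--Wills conjecture states that $S_{d,k}$ has the largest possible volume, and that it is the only maximizer unless $(d,k)=(3,1)$. See \cite[Conjecture 1.5]{BK} for this formulation.

Gennadiy Averkov, Jan Kr\"umpelmann and Nill proved the conjecture for simplices with $k=1$ \cite{AKN15}, and up to a factor $d+1$ for all simplices \cite{AKN20}. Gabriele Balletti, Alexander Kasprzyk and Nill \cite{BKN} proved it for reflexive polytopes. For arbitrary polytopes, the best bound we know of is
$$\vol(P)\leq\big(d(2d+1)t_{2d+1}\big)^dk$$
from \cite{AKN20}, which improves on Oleg Pikhurko's \cite{Pi}. This bound and that of Nill and Ziegler both grow like $2^{2^{2d+o(d)}}$, whereas $t_d^2$ grows like $2^{2^{d+O(1)}}$.

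\medskip

We prove the sharp bound for all $k$ at once. We write $P\cong P'$ if $P'$ is the image of $P$ under a map $x\mapsto Ux+v$ with $U\in{\rm GL}_d(\Z)$ and $v\in l\Z^d$.

\begin{theorem}\label{Main}
Let $d\geq4$ and $l\geq1$, or let $d=3$ and $l\geq2$. Let $P\subset\R^d$ be a lattice polytope with $|P^\circ\cap l\Z^d|=k$, and assume that $P$ is exceptional if $k=0$. Then
$$\Vol(P)\leq\frac{(k+1)\,t_d^2}{l},$$
and equality holds if and only if $P\cong S_{d,k}$.
\end{theorem}

For instance, let $l=1$. A hollow 4-dimensional lattice polytope with $\Vol(P)\geq1764$ either has a hollow 3-dimensional projection or is equivalent to the simplex $\conv(0,2e_1,3e_2,7e_3,42e_4)$.

The case $d=3$, $l=1$ is not covered by our proof, but it is known. For $k=0$ the bound is read off from the twelve maximal hollow polytopes determined in \cite{AWW,AKW}. The cases $k=1$ and $k=2$ are settled in \cite{Ka} and \cite{BK}, and $k\geq3$ in a recent preprint of Feihu Liu, Jinlong Tang, Sihao Tao and Zihao Zhang \cite{LTTZ}. Together with these results, Theorem \ref{Main} gives the Zaks--Perles--Wills conjecture in full.

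\medskip

The proof starts by choosing a projection $Q$ of $P$ that is small in a suitable sense and has the largest possible dimension. The fibre over an interior lattice point of $Q$ controls the volume of $P$ (Section \ref{small}). By the choice of $Q$, all projections of this fibre are large. In Sections \ref{large} and \ref{wide} we turn this into inequalities for an anti-blocking body. In Section \ref{count} we deduce that the fibre has too many lattice points unless it is a segment.

Several tools are borrowed. Projecting successively along short lattice vectors is the method of Ravi Kannan and L\'aszl\'o Lov\'asz \cite{KL}, also used in \cite{NZ}. The reduction of lattice point problems to anti-blocking bodies by Blaschke shaking is due to Ansgar Freyer and Eduardo Lucas \cite{FL}. The comparison with the Sylvester sequence follows K. Soundararajan \cite{So}. The equality case uses Averkov's product-sum inequalities \cite{Av}.

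\bigskip
\section{Small Projections}\label{small}

Let $Q\subset\R^j$ be a lattice polytope with centroid $g$, and let $y\in Q^\circ$. Define
$$h(Q,y):=\max_\lambda\frac{(j+1)\lambda(g)}{\lambda(y)},$$
where $\lambda$ runs over the nonzero affine functions that are nonnegative on $Q$. For $j=0$ we put $\Vol(Q)=h(Q,y)=1$.

For a facet $F$ let $\lambda_F$ be the lattice distance from $F$, and let $\Vol(F)\geq1$ be the normalized volume of $F$ in its own lattice. If $j\geq1$, every $\lambda$ as above is a nonnegative combination of the $\lambda_F$.

\begin{prop}\label{facet}
Every facet $F$ of $Q$ satisfies
$$(j+1)\lambda_F(g)\leq\Vol(Q)/\Vol(F),$$
with equality only if $Q$ is a pyramid over $F$. In particular, $h(Q,y)\leq\Vol(Q)$ for every $y\in Q^\circ\cap\Z^j$.
\end{prop}

\begin{proof}
Put $H=\Vol(Q)/\Vol(F)$ and $H'=\max_Q\lambda_F$. As $Q$ contains a pyramid of height $H'$ over $F$, we have $H'\leq H$, with equality only if $Q$ is this pyramid.

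Let $\varphi(\xi)=\vol(Q\cap\{\lambda_F\geq\xi\})/\vol(Q)$. By the Brunn--Minkowski theorem, $\varphi^{1/j}$ is concave on $[0,H']$. At $0$ it has value $1$ and derivative $-1/H$. Hence
$$\lambda_F(g)=\int_0^{H'}\varphi(\xi)\,d\xi\leq\int_0^{H'}(1-\xi/H)^j\,d\xi\leq\frac H{j+1},$$
and equality forces $H'=H$. The last claim follows from $\lambda_F(y)\geq1$.
\end{proof}

We need Berwald's inequality \cite{Be}. If $\varphi\geq0$ is concave on $Q$ and $n\geq1$, then
$$\binom{j+n}{j}\,\overline{\varphi^n}\leq\big((j+1)\,\overline\varphi\,\big)^n,$$
where the bar denotes the mean value over $Q$.

\begin{prop}\label{fibre}
Let $Q$ be the projection of a lattice polytope $P\subset\R^j\times\R^n$ to $\R^j$, and let $R\subset\R^n$ be the fibre over $y\in Q^\circ$. Then
$$\Vol(P)\leq\Vol(Q)\,h(Q,y)^n\,\Vol(R).$$
If $n=1$ and equality holds, then the fibre length $f$ is an affine function on $Q$, and $(j+1)f(g)=h(Q,y)f(y)$.
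\end{prop}

\begin{proof}
Let $\varphi(z)$ be the $n$-th root of the volume of the fibre over $z$. It is concave by the Brunn--Minkowski theorem. So there is an affine function $\lambda\geq\varphi$ on $Q$ with $\lambda(y)=\varphi(y)$. Then
$$(j+1)\overline\varphi\leq(j+1)\lambda(g)\leq h(Q,y)\varphi(y).$$
Insert this and Berwald's inequality into $\Vol(P)=(j+n)!\,\vol(Q)\,\overline{\varphi^n}$. Equality requires equality in both displayed steps, and in particular $\varphi=\lambda$.
\end{proof}

\begin{defi}\label{defsmall}
Let $Q\subset\R^j$ be a lattice polytope that is not hollow, and put $N=t_{j+1}/l$. We call $Q$ \emph{small} if $\Vol(Q)\leq N$, or if $\Vol(Q)h(Q,y)<N^2$ for some $y\in Q^\circ\cap l\Z^j$. The point $\R^0$ is small.
\end{defi}

By Proposition \ref{facet}, a small polytope has a point $y\in Q^\circ\cap l\Z^j$ with $h(Q,y)^2\leq\Vol(Q)h(Q,y)\leq N^2$. For this point
\begin{equation}\label{good}
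\Vol(Q)\,h(Q,y)^n\leq(t_{j+1}/l)^{n+1}\qquad\text{for all }n\geq1.
\end{equation}

\bigskip
\section{Convex Bodies With Large Projections}\label{large}

Let $u\geq1$ be an integer. Put $u_1=u$, $u_{i+1}=u_i(u_i+1)$ and
$$\beta_i=\frac u{u_i+1},\qquad T_n=\frac{u_{n+1}}{u^{n+1}},\qquad T_n^*=\frac{u_n^2}{u^{n+1}}.$$
Then $T_n>T_n^*$, and as in (\ref{sylv}) we have
\begin{equation}\label{beta}
\beta_1\cdots\beta_n=\frac1{T_n},\qquad\beta_1+\dots+\beta_n=1-\frac u{u_{n+1}}.
\end{equation}

\begin{defi}
Let $m\geq2$ and $u_{m-1}\geq6$. A convex body $K\subset\R^m$ is \emph{$u$-large} if $\Vol(K)\geq T_m^*$ and, for $1\leq n<m$, every $n$-dimensional projection of $K$ has normalized volume greater than $T_n$. For $u=1$ we also require that $K$ is a lattice polytope and that none of these projections is small with respect to $l=1$.
\end{defi}

Fix a $u$-large body $K$. For a convex body $L\subset\R^n$ let $\delta(L)$ be the largest $\xi$ such that $\xi v\in L-L$ for some $v\in\Z^n\setminus\{0\}$. Let $K_n$ be the projection of $K$ to the first $n$ coordinates, and put
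$$V_n=\Vol(K_n),\qquad\delta_n=\delta(K_n).$$
Thus $V_n>T_n$ for $n<m$, and $V_n\geq T_n^*$ for all $n\leq m$. Choosing a lattice basis successively for $n=m,m-1,\ldots,1$, we may assume that $\delta_n$ is attained by $v=e_n$. Then
\begin{equation}\label{mink}
V_n\leq n!\,\delta_n^n,\qquad\delta_{n-1}\leq2\delta_n.
\end{equation}
The first inequality is Blichfeldt's theorem. For the second, use the norm with unit ball $K_n-K_n$. Some vector $e_{n-1}+\xi e_n$ has norm $1/\delta_{n-1}$, and rounding $\xi$ to an integer gives $1/\delta_n\leq1/\delta_{n-1}+1/(2\delta_n)$.

\medskip

Shaking a convex body in direction $e_i$ means sliding every chord parallel to $e_i$ along its line until its lower end lies in $\{x_i=0\}$. The result is a convex body of the same volume. Let $A$ arise from $K$ by shaking in the directions $e_m,e_{m-1},\ldots,e_1$, in this order. It has the following properties, compare \cite[Section 3]{FL}.

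\begin{enumerate}
\item $A$ has at most as many interior lattice points as $K$. Indeed, among the open intervals of length $\xi$, the interval $(0,\xi)$ contains the fewest integers.

\item $A$ is anti-blocking: $A\subset\R^m_{\geq0}$, and $0\leq x'\leq x\in A$ implies $x'\in A$. Indeed, after shaking in direction $e_i$, the chords in the other directions can only grow when $x_i$ is lowered. So the later shakings preserve closedness under lowering $x_i$.

\item The section $A_n=A\cap(\R^n\times\{0\})$ has $\Vol(A_n)=V_n$, and the maximum of $x_n$ on $A$ is $\delta_n$. Indeed, the first shaking produces $K_{m-1}$ as the section $x_m=0$, and the later ones act within the hyperplanes on which $x_m$ is constant. By induction, $A_n$ is the body obtained from $K_n$ by the same procedure.
\end{enumerate}

Call $c\in\R^m_{\geq0}$ \emph{valid} if $\langle c,x\rangle\leq1$ for all $x\in A$. Write $c_I=\prod_{a\in I}c_a$. For a valid vector $c$ and $I\subset\{1,\ldots,n\}$ we have
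\begin{equation}\label{box}
c_n\leq\frac1{\delta_n},\qquad V_n\,c_I\leq\frac{n!}{|I|!}\prod_{a\leq n,\ a\notin I}\delta_a.
\end{equation}
The first inequality holds because $\delta_ne_n\in A$. The second holds because $A_n$ lies in the product of the simplex $\sum_{a\in I}c_ax_a\leq1$, $x_a\geq0$, with the intervals $[0,\delta_a]$, $a\notin I$.

In particular $c_1\cdots c_i<1/T_i$ for $i<m$. We want such a bound for any $i$ of the coordinates.

\begin{prop}\label{step}
Let $c$ be valid, $2\leq i<m$, $\theta\geq1$ and $u_i\geq2\theta(i+1)$. If $c_I\leq\theta/T_{i-1}$ whenever $|I|=i-1$, then $c_I\leq1/T_i$ whenever $|I|=i$.
\end{prop}

\begin{proof}
Suppose that $|I|=i$ and $c_I>1/T_i$. Then $n:=\max I=i+r$ with $r\geq1$. Every $a\in I$ satisfies $c_a>T_{i-1}/(\theta T_i)=\beta_i/\theta$, and hence $\delta_a<\theta/\beta_i$.

Let $a_1>\dots>a_r$ be the elements of $\{1,\ldots,n\}\setminus I$. The next element of $I$ above $a_\nu$ is at most $a_\nu+\nu$. So (\ref{mink}) gives $\delta_{a_\nu}<2^\nu\theta/\beta_i$, and (\ref{box}) gives
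$$V_n<T_i\prod_{\nu=1}^r\frac{(i+\nu)2^\nu\theta}{\beta_i}.$$
We have $(i+\nu)2^\nu\theta\leq u_{i+\nu-1}$. For $\nu=1$ this is assumed, and each step multiplies the left side by at most $3$ and the right side by at least $7$. Moreover
$$\frac{T_{i+1}^*}{T_i}=\frac{u_i}{\beta_i},\qquad\frac{T^*_{i+\nu}}{T^*_{i+\nu-1}}=\frac{(u_{i+\nu-1}+1)^2}u\geq\frac{u_{i+\nu-1}}{\beta_i}.$$
It follows that $V_n<T_n^*$, a contradiction.
\end{proof}

\begin{prop}\label{products}
Let $u\geq2$ and let $c$ be valid. Then $c_n<\beta_1$ for all $n$, and $c_I\leq1/T_i$ whenever $1\leq|I|=i<m$.
\end{prop}

\begin{proof}
For the first claim it suffices, by (\ref{mink}) and (\ref{box}), to show $V_n>n!\,T_1^n$, where $T_1=1/\beta_1=1+1/u$. For $n=1$ this is assumed.

Next, $T_2^*=(u+1)^2/u\geq2T_1^2$, with equality only for $u=2$. In that case $m\geq3$, and so $V_2>T_2>T_2^*$.

For $n\geq3$ we have $u_{n-1}\geq2n$, and thus $T_n^*/T_{n-1}^*>u_{n-1}>nT_1$. Hence $V_n\geq T_n^*>n!\,T_1^n$.

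The second claim now follows by induction from Proposition \ref{step} with $\theta=1$.
\end{proof}

\bigskip
\section{Lattice Polytopes of Width at Least Three}\label{wide}

For $u=1$ the first terms of the sequence $u_i$ are too small for Proposition \ref{step}, and we use integrality instead. The width of a lattice polytope is the least length of a 1-dimensional projection. L. Fejes T\'oth and E. Makai \cite{FM} proved that a planar convex body of lattice width $w$ has area at least $3w^2/8$.

\begin{prop}\label{polygon}
Let $Q$ be a lattice polygon of width at least $3$. Then $\delta(Q)\geq5/2$, or else $\Vol(Q)=7$ and $\delta(Q)\geq7/3$.
\end{prop}

\begin{proof}
Suppose that $\delta(Q)<5/2$. The symmetric lattice polygon $D=Q-Q$ then contains no nonzero point of $\frac52\Z^2$. So its lattice points are pairwise incongruent modulo $5$, and there are at most $25$ of them. If the width of $Q$ were at least $4$, we would have $\vol(D)\geq4\vol(Q)\geq24$, and Pick's formula would give more than $25$ lattice points.

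So we may assume that $D\subset\{|x_1|\leq3\}$ and that $D$ has a lattice point with $x_1=3$. Its second coordinate is not divisible by $3$, so we may take it to be $(3,1)$. The only other possible lattice point of $D$ with $x_1=3$ is $(3,2)$.

Let $(a,b)\in D$ with $b\geq0$. The segment from $(3,1)$ to $(-a,-b)$ meets the first axis at $(3b-a)/(b+1)$. If $a\geq0$, the segment from $(a,b)$ to $(-3,-1)$ meets the second axis at $(3b-a)/(a+3)$. Both numbers are less than $5/2$, so
$$b<2a+5,\qquad\text{and}\qquad6b<7a+15\ \text{ if }a\geq0.$$
Therefore the only possible lattice points of $D$ with $x_2\geq3$ are $(1,3)$, $(2,3)$ and $(2,4)$. The only possible one with $x_2-x_1\geq3$ is then $(-1,2)$. Points of both kinds exist, as the width of $Q$ is $3$.

The segments from $(-1,2)$ to $(1,3)$, $(2,4)$ and $(2,3)$ meet the second axis at $5/2$, $8/3$ and $7/3$ respectively. Hence $(2,3)\in D$ and $\delta(Q)\geq7/3$.

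The hexagon with vertices $\pm(3,1)$, $\pm(2,3)$, $\pm(-1,2)$ has area $21$ and six boundary lattice points. It thus has $25$ lattice points and equals $D$. The lattice perimeter of $D$ is twice that of $Q$, so $Q$ is a triangle. Finally $\Vol(Q)=\vol(D)/3=7$.
\end{proof}

\begin{prop}\label{productsone}
Let $K$ be $1$-large and let $c$ be valid. Then $c_I$ is at most $3/7$, $1/6$, $1/39$ for $|I|=1,2,3$ respectively, and $c_I\leq1/T_i$ whenever $4\leq|I|=i<m$.
\end{prop}

\begin{proof}
Here $m\geq4$, the width of $K$ is at least $3$, and $V_3\geq43$, $V_4\geq1764$. We first show that
\begin{equation}\label{deltas}
\delta_1\geq3,\quad\delta_2\geq\frac73,\quad\delta_3\geq\frac{12}5,\quad\delta_4\geq\frac{35}{12},\quad\delta_n\geq7\ \text{ for }n\geq5.
\end{equation}
The first two bounds follow from the width and Proposition \ref{polygon}. The last two follow from (\ref{mink}), since $24\,(35/12)^4<1764$ and $u_n^2\geq7^nn!$ for $n\geq5$.

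Suppose that $\delta_3<12/5$. Then $V_3\leq82$ by (\ref{mink}). Put $\xi=5/12$ if $V_3\leq60$, and $\xi=2/5$ otherwise. As $\xi\delta_3<1$, the body $\xi K_3$ maps injectively to $\R^3/\Z^3$. Its image $X$ has measure $\xi^3V_3/6>1/2$, so $X+X$ is the whole torus. Hence every translate of $2\xi K_3$ contains a lattice point.

In particular there is a lattice point $y\in(1-2\xi)g+2\xi K_3$, where $g$ is the centroid of $K_3$. It is an interior point, and $h(K_3,y)\leq4/(1-2\xi)$. Thus
$$V_3\,h(K_3,y)\leq\max\{60\cdot24,\ 82\cdot20\}<42^2.$$
So $K_3$ is small, a contradiction. This proves (\ref{deltas}), and with it the claim for $|I|=1$.

\medskip
\noindent\textbf{Case 1: $|I|=2$.} By (\ref{deltas}) we have $c_I\leq1/6$, unless $I=\{2,3\}$ and $\delta_2<5/2$. In that case $V_2=7$. On $A_3$ we have $c_3x_3\leq1-c_2x_2$, and the centroid of $A_2$ has second coordinate at least $\delta_2/3$. Integration over $A_2$ gives $c_3V_3\leq V_2(3-c_2\delta_2)$. Since $c_2\delta_2\leq1$, we obtain
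$$c_2c_3\leq\frac{V_2}{V_3\delta_2}\,c_2\delta_2(3-c_2\delta_2)\leq\frac{2V_2}{V_3\delta_2}\leq\frac6{43}<\frac16.$$

\medskip
\noindent\textbf{Case 2: $|I|=3$.} If $I=\{1,2,3\}$, then $c_I\leq1/43$. If $\max I\geq5$, then $c_I\leq1/42$ by Case 1 and (\ref{deltas}). There remains $I=\{1,2,3,4\}\setminus\{a\}$ with $a\leq3$. By (\ref{box}) and (\ref{mink}),
$$1764\,c_I\,c_{a+1}\leq4\delta_ac_{a+1}\leq8.$$
The set $I'=I\setminus\{a+1\}$ is $\{3,4\}$, $\{1,4\}$ or $\{1,2\}$, so $c_{I'}\leq1/7$ by (\ref{deltas}). Hence
$$c_I^2=c_I\,c_{a+1}\,c_{I'}\leq\frac8{7\cdot1764}<\frac1{39^2}.$$

\medskip
\noindent\textbf{Case 3: $|I|\geq4$.} Apply Proposition \ref{step} with $\theta=2$ for $i=4$, where $u_4=T_3=42$. Then apply it with $\theta=1$ for $i\geq5$.
\end{proof}

\bigskip
\section{Lattice Polytopes With $k$ Interior Points}\label{count}

We use the following classical form of majorization, as in \cite{So}.

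\begin{prop}\label{major}
Let $b_1\geq\dots\geq b_m\geq0$ and $\gamma_1,\ldots,\gamma_m>0$ satisfy $b_1\cdots b_n\leq\gamma_1\cdots\gamma_n$ for all $n\leq m$. Then $\sum b_i\leq\sum\gamma_i$, with equality only if $b_i=\gamma_i$ for all $i$.
\end{prop}

\begin{proof}
We may discard the indices with $b_i=0$. We have $\gamma_i-b_i\geq b_i\log(\gamma_i/b_i)$, with equality only if $\gamma_i=b_i$. With $b_{m+1}=0$,
\[
\sum_ib_i\log\frac{\gamma_i}{b_i}=\sum_n(b_n-b_{n+1})\log\frac{\gamma_1\cdots\gamma_n}{b_1\cdots b_n}\geq0.\qedhere
\]
\end{proof}

\begin{prop}\label{counting}
A $u$-large body $K\subset\R^m$ with at most $k$ interior lattice points satisfies $\Vol(K)<(k+1)T_m^*$.
\end{prop}

\begin{proof}
Suppose that $\Vol(K)\geq(k+1)T_m^*$, and let $A$ be as in Section \ref{large}. We first find integers $p\geq0$, $q\geq1$ with $p+q=m$ and numbers $b_1\geq\dots\geq b_m\geq0$ with sum $1$ such that
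\begin{enumerate}
\item[(a)] $b_1,\ldots,b_p$ are $p$ of the coordinates of a valid vector,
\item[(b)] $b_{p+1}=\dots=b_m$,
\item[(c)] $b_1\cdots b_m\leq2^{q-1}/T_m^*$.
\end{enumerate}

\medskip
\noindent\textbf{Case 1: $\one\notin A^\circ$.} Separating $\one$ from $A-\R^m_{\geq0}$ gives a valid vector $c$ with coordinate sum $1$. Take $q=1$ and let the $b_i$ be its coordinates in decreasing order. Then (c) follows from (\ref{box}).

\medskip
\noindent\textbf{Case 2: $\one\in A^\circ$.} Let $x$ maximize $\sum\log x_i$ on the set of points of $A$ with all coordinates at least $1$. Put $J=\{i:x_i>1\}$ and $q=|J|\geq1$. Since $\one\in A^\circ$, the multiplier rule for convex programs applies. It gives an outer normal vector of $A$ at $x$ with coordinates $1/x_i+\nu_i$, where $\nu_i\geq0$ for all $i$ and $\nu_i=0$ for $i\in J$.

Scale this vector to a valid vector $c$ with $\langle c,x\rangle=1$. The numbers $c_ix_i$ take their least value at every $i\in J$, and they equal $c_i$ for $i\notin J$. Let the $b_i$ be these numbers in decreasing order. Then (a) and (b) hold.

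Let $z$ be a lattice point with $1\leq z_i<x_i$ for $i\in J$ and $z_i=1$ otherwise. For small $\varepsilon>0$ we have $z\leq(1-\varepsilon)x+\varepsilon\one\in A^\circ$, so $z\in A^\circ$. Hence $\prod_{i\in J}(\lceil x_i\rceil-1)\leq k$. Repeated use of the inequality $(a+1)(a'+1)\leq2(aa'+1)$ for $a,a'\geq1$ gives
\begin{equation}\label{ceil}
\prod_i\lceil x_i\rceil\leq2^{q-1}(k+1).
\end{equation}
On the other hand, (\ref{box}) gives
\begin{equation}\label{tangent}
(k+1)T_m^*\leq V_m\leq\frac{x_1\cdots x_m}{b_1\cdots b_m}.
\end{equation}
This proves (c).

\medskip

Now define $\gamma>0$ by $\gamma^q=2^{q-1}T_p/T_m^*$, and put
$$(\gamma_1,\ldots,\gamma_m)=(\beta_1,\ldots,\beta_p,\gamma,\ldots,\gamma).$$
If $u=1$ and $p\geq3$, we modify this sequence. We replace its first $\min\{p,4\}$ entries, taken from $\frac12,\frac13,\frac17,\frac1{43}$, by the corresponding entries of
$$\tfrac37,\ \tfrac7{18},\ \tfrac2{13},\ \tfrac{13}{602}.$$
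Their partial products are $\frac37,\frac16,\frac1{39},\frac1{1806}$. The modification lowers the sum and does not lower $\gamma_1\cdots\gamma_p$.

The inequality $b_1\cdots b_n\leq\gamma_1\cdots\gamma_n$ holds for $n\leq p$ by (a) and Propositions \ref{products} and \ref{productsone}. It holds for $n=m$ by (c). It holds in between because, by (b), both sides are geometric progressions for $p\leq n\leq m$.

Put $\tau=u_{p+1}$. Proposition \ref{major} and (\ref{beta}) give
$$1\leq1-\frac u\tau+q\gamma.$$
This inequality is strict if $p\geq1$: either the sequence was modified, or $b_1<\beta_1=\gamma_1$. Since $\gamma^q=2^{q-1}u^q\tau/u_m^2$, it is equivalent to
\begin{equation}\label{final}
\tau_q^2\leq q^q\,2^{q-1}\,\tau^{q+1},
\end{equation}
where $\tau_1=\tau$ and $\tau_{i+1}=\tau_i(\tau_i+1)$, so that $\tau_q=u_m$.

For $q=1$ the two sides of (\ref{final}) are equal while $p\geq1$, a contradiction. So $q\geq2$, and $\tau_{q-1}=u_{m-1}\geq6$. This leaves three ranges, and (\ref{final}) fails at the following values of $q$.
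\begin{itemize}
\item If $\tau\geq6$, it fails for $q=2$, since $(\tau+1)^2>8\tau$.
\item If $2\leq\tau\leq5$, then $q\geq3$. It fails for $q=3$, since $\tau_3/\tau^2\geq21/2$ and $(21/2)^2>108$.
\item If $\tau=1$, then $q\geq4$. It fails for $q=5$, since $1806^2>50000$.
\end{itemize}
From these values on we have $\tau_q\geq6(q+1)$. Passing from $q$ to $q+1$ multiplies the left side of (\ref{final}) by $(\tau_q+1)^2$ and the right side by less than $6(q+1)\tau$. So (\ref{final}) also fails for all larger $q$.

\medskip

There remains $\tau=1$ and $q=4$. Then $u=1$, $m=4$, we are in Case 2, and all $b_i$ equal $1/4$. By (\ref{ceil}) and (\ref{tangent}),
$$\prod_i\frac{x_i}{\lceil x_i\rceil}\geq\frac{1764}{256\cdot8}>\frac56.$$
As $\lceil x_i\rceil\geq2$, every $x_i$ exceeds $5/3$. Hence $\one\in\frac35A$ and $\one+\frac25A\subset A$. Rounding down the coordinates of an interior point of $\one+\frac25A$ gives an interior lattice point of $A$ (compare \cite[Proposition 1.6]{FL}). Therefore
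$$k\geq\Big(\frac25\Big)^4\vol(A)\geq\frac{16}{625}\cdot\frac{1764}{24}\,(k+1)>k+1,$$
which is absurd.
\end{proof}

The next proposition serves the equality case. For $l=1$ it follows from \cite{AKN15}, and related results for general $l$ are in \cite{Am}. We include a proof along the lines of \cite{Av,So}.

\begin{prop}\label{simplex}
Let $Q=\conv(v_0,\ldots,v_n)\subset\R^n$ be a lattice simplex with $\Vol(Q)=N=t_{n+1}/l$ and $Q^\circ\cap l\Z^n=\{y\}$. Assume that the barycentric coordinate of $y$ at $v_0$ is $1/N$. Then $Q\cong\conv(0,s_1e_1,\ldots,s_ne_n)$, with $y$ corresponding to $l\one$.
\end{prop}

\begin{proof}
Let $l\alpha_1\geq\dots\geq l\alpha_n$ be the barycentric coordinates of $y$ at $v_1,\ldots,v_n$. We claim that
\begin{equation}\label{prodsum}
\alpha_1\cdots\alpha_r\leq1-l(\alpha_1+\dots+\alpha_r)\qquad(1\leq r\leq n).
\end{equation}
For $z\in\R^r$ put $\sigma=z_1+\dots+z_r$. The right side of (\ref{prodsum}) is the determinant of the linear forms $z_i-l\alpha_i\sigma$. If (\ref{prodsum}) fails, Minkowski's theorem gives $z\in\Z^r\setminus\{0\}$ with $|z_i-l\alpha_i\sigma|<\alpha_i$ for all $i$. Then $\sigma\neq0$, and we may assume $\sigma>0$.

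The point $y+l\sum z_i(y-v_i)$ lies in $l\Z^n$. Its barycentric coordinates at $v_1,\ldots,v_r$ are $l(\alpha_i+l\alpha_i\sigma-z_i)>0$, and the others are those of $y$ multiplied by $1+l\sigma$. So it is a second interior point. This contradiction proves (\ref{prodsum}).

\medskip

We show by induction on $r$ that $\sum_{i\leq r}\alpha_i\geq\sum_{i\leq r}1/s_i$ implies $\alpha_i=1/s_i$ for all $i\leq r$. By (\ref{prodsum}) and (\ref{sylv}), the hypothesis gives $\prod_{i\leq r}\alpha_is_i\leq1$. Choose $a\leq r$ maximal with $\prod_{i=a}^r\alpha_is_i\leq1$. Then $\prod_{i=a}^{a'}\alpha_is_i\leq1$ for $a\leq a'\leq r$, and Proposition \ref{major} gives
$$\sum_{i=a}^r\alpha_i\leq\sum_{i=a}^r\frac1{s_i}.$$
So the hypothesis also holds for $a-1$, and $\alpha_i=1/s_i$ for $i<a$. This forces equality in the last display, and hence $\alpha_i=1/s_i$ for $a\leq i\leq r$ as well.

For $r=n$ the hypothesis holds by (\ref{sylv}). So the affine map with $v_0\mapsto0$ and $v_i\mapsto s_ie_i$ sends $y$ to $l\one$. It sends the lattice simplex $\conv(y,v_1,\ldots,v_n)$ to $\conv(l\one,s_1e_1,\ldots,s_ne_n)$, and both have normalized volume $1$. Hence the map is unimodular. As $y$ and $l\one$ lie in $l\Z^n$, it preserves $l\Z^n$.
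\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{Main}]
The assumption on $d$ and $l$ gives $t_{d-1}\geq6$. By Example \ref{example} it suffices to show that $\Vol(P)\geq(k+1)t_d^2/l$ implies $P\cong S_{d,k}$.

No projection of $P$ of dimension at most $d-1$ is hollow, since each factors through one of dimension $d-1$. Let $j\leq d-1$ be maximal such that $P$ has a small projection $Q$ of dimension $j$. We may assume that $Q$ is the projection to the first $j$ coordinates. Put $m=d-j$.

\medskip
\noindent\textbf{Case 1: $m\geq2$.} Put $u=t_{j+1}$, so that $u_n=t_{j+n}$ and $u_{m-1}\geq6$. Choose $y\in Q^\circ\cap l\Z^j$ as in (\ref{good}), and write the fibre of $P$ over $y$ as $lK$. Then $K\subset\R^m$ has at most $k$ interior lattice points.

Let $\psi$ map $\Z^m$ linearly onto $\Z^n$, where $1\leq n\leq m$. The polytope $P'=({\rm id}\times\psi)(P)$ is a projection of $P$. It projects onto $Q$, and its fibre over $y$ is $l\psi(K)$. By Proposition \ref{fibre} and (\ref{good}),
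$$\Vol(P')\leq\frac{u^{n+1}}l\,\Vol(\psi(K)).$$
If $n<m$, then $P'$ is not small. So $\Vol(P')>u_{n+1}/l$ and $\Vol(\psi(K))>T_n$. For $n=m$ we get $\Vol(K)\geq(k+1)T_m^*$. If $u=1$, then $l=1$, $j=0$ and $K=P$, so the additional requirements for $u=1$ hold too. Thus $K$ is $u$-large, and this contradicts Proposition \ref{counting}.

\medskip
\noindent\textbf{Case 2: $m=1$.} Put $N=t_d/l$. Let $f$ be the fibre length on $Q$, and let $g$ be the centroid of $Q$. Every $y\in Q^\circ\cap l\Z^{d-1}$ satisfies $f(y)\leq l(k+1)$, so Proposition \ref{fibre} gives
$$l(k+1)N^2\leq\Vol(P)\leq\Vol(Q)\,h(Q,y)\,f(y)\leq l(k+1)\,\Vol(Q)\,h(Q,y).$$
As $Q$ is small, it follows that $\Vol(Q)\leq N$, and then $h(Q,y)\leq N$ by Proposition \ref{facet}. So equality holds throughout, which proves the volume bound. Moreover $\Vol(Q)=N$, the function $f$ is affine, and for every such $y$
\begin{equation}\label{equal}
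f(y)=l(k+1),\qquad d\,f(g)=Nf(y).
\end{equation}

Write $f$ as a nonnegative combination of the $\lambda_F$, and let $F$ be a facet with positive coefficient. Every facet $F'$ satisfies
$$d\,\lambda_{F'}(g)\leq N/\Vol(F')\leq N\lambda_{F'}(y),$$
so by (\ref{equal}) equality holds for $F$. Hence $F$ is a unimodular simplex, $Q$ is a pyramid of height $N$ over $F$, and $\lambda_F(y)=1$ for every $y\in Q^\circ\cap l\Z^{d-1}$. The section of $Q$ at height $1$ is a translate of $(1-1/N)F$, which contains at most one lattice point. So $y$ is unique. By Proposition \ref{simplex} we may assume that
$$Q=\conv(0,s_1e_1,\ldots,s_{d-1}e_{d-1}),\qquad y=l\one.$$

The barycentric coordinates of $y$ are $1/N$ at the origin and $l/s_i>1/N$ at $s_ie_i$. Since $d\,f(g)$ is the sum of the values of $f$ at the vertices, (\ref{equal}) gives $f(s_ie_i)=0$ and $f(0)=(k+1)t_d$. The upper boundary of $P$ is concave, the lower one is convex, and their difference is affine. So both are affine, and $P$ is a simplex with vertices
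$$(0,r_0),\qquad(0,r_0+(k+1)t_d),\qquad(s_ie_i,r_i)\quad(1\leq i<d),$$
where all $r_i$ are integers.

The open fibre over $y$ has length $l(k+1)$ and contains at most $k$ multiples of $l$. So its lower end is a multiple of $l$, that is,
$$\frac{r_0}{t_d}+\sum_{i=1}^{d-1}\frac{r_i}{s_i}\in\Z.$$
Multiplying by $t_d=ls_1\cdots s_{d-1}$ shows that $l$ divides $r_0$. After a translation in $l\Z^d$ we have $r_0=0$. Then $s_i$ divides $r_i$ for each $i$, because the $s_i$ are pairwise coprime. A unimodular shear now makes all $r_i$ zero, and so $P\cong S_{d,k}$.
\end{proof}

\bigskip
\begin{thebibliography}{AKN20}

\bibitem[Am]{Am} F. Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016), 4418--4448.

\bibitem[Av]{Av} G. Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. \textbf{26} (2012), 515--526.

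\bibitem[AKN15]{AKN15} G. Averkov, J. Kr\"umpelmann and B. Nill, \emph{Largest integral simplices with one interior integral point: Solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015), 118--166.

\bibitem[AKN20]{AKN20} G. Averkov, J. Kr\"umpelmann and B. Nill, \emph{Lattice simplices with a fixed positive number of interior lattice points: A nearly optimal volume bound}, Int. Math. Res. Not. (2020), arXiv:1710.08646.

\bibitem[AKW]{AKW} G. Averkov, J. Kr\"umpelmann and S. Weltge, \emph{Notions of maximality for integral lattice-free polyhedra: the case of dimension three}, Math. Oper. Res. \textbf{42} (2017), 1035--1062.

\bibitem[AWW]{AWW} G. Averkov, C. Wagner and R. Weismantel, \emph{Maximal lattice-free polyhedra: finiteness and an explicit description in dimension three}, Math. Oper. Res. \textbf{36} (2011), 721--742.

\bibitem[BK]{BK} G. Balletti and A. M. Kasprzyk, \emph{Three-dimensional lattice polytopes with two interior lattice points}, arXiv:1612.08918.

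\bibitem[BKN]{BKN} G. Balletti, A. M. Kasprzyk and B. Nill, \emph{On the maximum dual volume of a canonical Fano polytope}, Forum Math. Sigma \textbf{10} (2022), e109.

\bibitem[Be]{Be} L. Berwald, \emph{Verallgemeinerung eines Mittelwertsatzes von J. Favard f\"ur positive konkave Funktionen}, Acta Math. \textbf{79} (1947), 17--37.

\bibitem[FM]{FM} L. Fejes T\'oth and E. Makai, Jr., \emph{On the thinnest non-separable lattice of convex plates}, Studia Sci. Math. Hungar. \textbf{9} (1974), 191--193.

\bibitem[FL]{FL} A. Freyer and E. Lucas, \emph{Interpolating between volume and lattice point enumerator with successive minima}, Monatsh. Math. \textbf{198} (2022), arXiv:2105.13090.

\bibitem[He]{He} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. \textbf{105} (1983), 183--191.

\bibitem[KL]{KL} R. Kannan and L. Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

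\bibitem[Ka]{Ka} A. M. Kasprzyk, \emph{Canonical toric Fano threefolds}, Canad. J. Math. \textbf{62} (2010), 1293--1309.

\bibitem[LZ]{LZ} J. C. Lagarias and G. M. Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991), 1022--1035.

\bibitem[LTTZ]{LTTZ} F. Liu, J. Tang, S. Tao and Z. Zhang, \emph{The Zaks--Perles--Wills volume conjecture I: three-dimensional lattice polytopes}, arXiv:2611.22337.

\bibitem[NZ]{NZ} B. Nill and G. M. Ziegler, \emph{Projecting lattice polytopes without interior lattice points}, Math. Oper. Res. \textbf{36} (2011), 462--467.

\bibitem[Pi]{Pi} O. Pikhurko, \emph{Lattice points in lattice polytopes}, Mathematika \textbf{48} (2001), 15--24.

\bibitem[So]{So} K. Soundararajan, \emph{Approximating 1 from below using $n$ Egyptian fractions}, arXiv:math/0502247.

\bibitem[Tr]{Tr} J. Treutlein, \emph{3-dimensional lattice polytopes without interior lattice points}, arXiv:0809.1787.

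\bibitem[ZPW]{ZPW} J. Zaks, M. A. Perles and J. M. Wills, \emph{On lattice polytopes having interior lattice points}, Elem. Math. \textbf{37} (1982), 44--46.

\end{thebibliography}

\end{document}
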